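\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\fh}{\mathfrak h}
\newcommand{\1}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Reflection positivity and conformal invariance\\ of the critical Dyson model}
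\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this article we prove conformal invariance for the critical Ising chain with couplings $|i-j|^{-2H}$, for every $1/2<H<1$. The spin correlations of all orders are asymptotically covariant under M\"obius transformations, and every subsequential scaling limit is invariant under the complementary series representation of $\PGL_2(\R)$ attached to fractional Brownian motion with Hurst index $H$. For $H>3/4$ we show that none of these limits is Gaussian. The proof of invariance is non-perturbative. It rests on asymptotic equality in a reflection positivity inequality for Ising models on polygons.
\end{abstract}

\tableofcontents

\section{Introduction}

\emph{Reflection positivity} is the condition which provides a euclidean field with a Hilbert space of states (\cite{OS73}), and it is a basic source of inequalities for lattice spin systems (\cite{FILS78}). In this paper we use it to prove that a lattice model acquires, at large distances, a symmetry which the lattice does not have.

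The symmetry in question is projective invariance. For $\frac12<H<1$, the group $\PGL_2(\R)$ of M\"obius transformations acts by
\begin{equation}\label{eq:U}
(U_gh)(x)=|(g^{-1})'(x)|^H\,h(g^{-1}.x)
\end{equation}
unitarily on the Hilbert space $\cH_H$ defined by the kernel $H(2H-1)|x-y|^{2H-2}$. This is a complementary series representation, and it is reflection positive (\cite{NO14}). Jorgensen, Neeb and \'Olafsson \cite{JNO18} realize fractional Brownian motion in $\cH_H$ and derive its projective invariance from \eqref{eq:U}. (They include a factor $\operatorname{sgn}\det g$, which has no effect on the symmetric laws considered here.) In that Gaussian setting, invariance is a property of the covariance kernel.

Following Polyakov \cite{Po70}, one expects the same symmetry in interacting systems at a critical point. On the line, the basic example is the \emph{Dyson model} \cite{Dy69}, whose spins $\sigma_i=\pm1$, $i\in\Z$, have the formal weight
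\[ \exp\Big(\beta\sum_{i<j}|i-j|^{-2H}\sigma_i\sigma_j\Big). \]
Our central result confirms this expectation. At the critical value of $\beta$, for every $\frac12<H<1$, every even $k$, all distinct $x_1,\dots,x_k\in\R$ and every $g\in\PGL_2(\R)$ with $g.x_j\ne\infty$,
\begin{equation}\label{eq:main}
\lim_{n\to\infty}
\frac{\E(\sigma_{\lfloor n\,g.x_1\rfloor}\cdots\sigma_{\lfloor n\,g.x_k\rfloor})}
{\E(\sigma_{\lfloor nx_1\rfloor}\cdots\sigma_{\lfloor nx_k\rfloor})}
=\prod_{j=1}^k|g'(x_j)|^{H-1}
\end{equation}
(Corollary~\ref{cor:ratio}). Every subsequential limit of the fields $n^{-H}\sum_i\sigma_i\delta_{i/n}$ is invariant under \eqref{eq:U}, is reflection positive, and has the covariance of fractional Brownian noise up to a positive factor (Theorems~\ref{thm:inv} and~\ref{thm:limit}). Scale invariance is part of the conclusion. For $H>\frac34$, all these limits are non-Gaussian (Theorem~\ref{thm:nongauss}). We do not prove that the limit is independent of the subsequence.

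The idea is to place the chain in a family of Ising models which is closed under projective reflections. These models live on polygons. Cutting a polygon $P$ into arcs $A,B$ and doubling each arc gives an inequality
\[ Z(P)^2\le Z(P_A)Z(P_B) \]
between partition functions. For the polygons we need, $\log Z$ is bounded above once its bulk term is removed, and criticality provides examples for which it is also bounded below. A maximum principle then forces asymptotic equality. Equality in the Cauchy--Schwarz inequality means that the exterior of a long interval acts on the interval as its image under inversion does, and this yields the symmetry.

We proceed as follows. Section~\ref{sec:2} introduces the model. In Section~\ref{sec:3} we define the polygons and establish their reflection positivity. The bounds on the free energy and the maximum principle are proved in Section~\ref{sec:4}, and projective invariance is deduced in Section~\ref{sec:5}. Section~\ref{sec:6} treats the fourth cumulant, and Section~\ref{sec:7} lists what remains open. The results on Ising ferromagnets that we quote are stated in Appendix~\ref{app}.

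For $H\le\frac34$ the scaling limits are known to be Gaussian (Panis \cite{Pa23}; see also \cite{AF88}), so that the main interest lies in the range $H>\frac34$. Conformal invariance of the long-range Ising model was derived to all orders of perturbation theory by Paulos, Rychkov, van Rees and Zan \cite{PRRZ16}, and the mathematical problem is discussed by Abdesselam \cite{Ab18}. Critical exponents of weakly coupled long-range models close to the Gaussian threshold were obtained by Slade \cite{Sl18}. For critical long-range percolation, Hutchcroft \cite{Hu25} determines connection probabilities up to constants by M\"obius covariant expressions. For the planar nearest neighbor model, which is exactly solvable, conformal covariance of the spin correlations is a theorem of Chelkak, Hongler and Izyurov \cite{CHI15}. We know of no earlier proof of \eqref{eq:main} for any $H>\frac34$.

Our method has two sources. Frank and Lieb \cite{FL10} use positivity under inversions to identify the optimizers of the Hardy--Littlewood--Sobolev inequality. In the physics literature, the $g$-theorem (\cite{AL91,FK04}), in particular in the form given by Cuomo, Komargodski and Raviv-Moshe \cite{CKR22}, relates the subleading free energy of a circular defect to the failure of conformal invariance. Proposition~\ref{prop:max} may be read as a lattice counterpart of this relation.

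\section{The Dyson model and its scaling limits}\label{sec:2}

Throughout, we fix $H\in(\frac12,1)$ and put $s:=2H$ and $\Delta:=1-H$. We write $\beta\in(0,\infty)$ for the critical inverse temperature of the Dyson model and $\E$ for the expectation in its unique Gibbs measure at $\beta$ (see (A4) in the appendix). Positive constants $c,C$ depend only on $H$ unless we say otherwise. By Lemma~\ref{lem:two},
\begin{equation}\label{eq:two}
0\le \E(\sigma_0\sigma_k)\le C(1+|k|)^{s-2}
\quad\text{and}\quad
\sum_{k=0}^n\E(\sigma_0\sigma_k)\ge c\,(n+1)^{s-1}.
\end{equation}
For $\gamma>0$, the \emph{pressure} is
\[ p(\gamma):=\lim_{n\to\infty}\frac1n\log\sum_{\sigma\in\{\pm1\}^n}\exp\Big(\gamma\sum_{i<j}|i-j|^{-s}\sigma_i\sigma_j\Big). \]
It is Lipschitz with constant $\zeta(s)=\sum_{k\ge1}k^{-s}$.

\begin{defn}
(a) Let $\cC$ be the space of continuous real functions on $\R^2\setminus\{0\}$ with $h(tv)=|t|^{-s}h(v)$ for $t\in\R^\times$. We identify $h$ with the function $h(x):=h(1,x)$ on $\R$. With
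\[ \|h\|:=\sup_{x\in\R}\,(1+x^2)^H|h(x)|, \]
$\cC$ is a separable Banach space. The action \eqref{eq:U} on $\cC$ is composition with linear maps of determinant $\pm1$, and it is strongly continuous.

(b) For any function $h$ on $\R$ with $\|h\|<\infty$ we put
\[ \phi_n(h):=n^{-H}\sum_{k\in\Z}h(k/n)\sigma_k. \]
The sum converges absolutely. For $h\in\cC$ it equals $\sum_kh(D_n(1,k))\sigma_k$, where $D_n:=\operatorname{diag}(n^{1/2},n^{-1/2})$.

(c) A \emph{scaling limit} is a limit $(\phi(h))_{h\in\cC}$ of a subsequence of $(\phi_n(h))_{h\in\cC}$ in the sense of finite dimensional distributions.
\end{defn}

\begin{lem}\label{lem:var}
If $\|h\|<\infty$, then
\[ \E(\phi_n(h)^2)\le C\|h\|\,\frac1n\sum_k|h(k/n)|\le C'\|h\|^2, \]
and each moment of $\phi_n(h)$ is bounded in $n$. Every subsequence of $(\phi_n)$ has a further subsequence converging to a scaling limit.
\end{lem}

\begin{proof}
Separating the terms with $|k-l|\le n$ from the others, we find
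\[ \sum_l(1+l^2/n^2)^{-H}(1+|k-l|)^{s-2}\le Cn^{s-1} \]
uniformly in $k$. With \eqref{eq:two} this gives the variance bound. Higher moments are bounded by (A1) and (A2). The last assertion follows by a diagonal argument on a countable dense subset of $\cC$.
\end{proof}

\section{Reflection positivity for polygons}\label{sec:3}

In this section we attach Ising models to polygons in the plane and express their partition functions as scalar products. We write $[v,w]:=\det(v,w)$ for $v,w\in\R^2$.

\subsection{Polygons and their doubles}

\begin{defn}
(a) A \emph{polygon} $P$ with $N=N(P)\ge3$ vertices is a sequence $(v_i)_{i\in\Z}$ in $\R^2$ such that
\[ v_{i+N}=-v_i,\qquad [v_i,v_{i+1}]=1,\qquad [v_i,v_j]>0\ \text{ for }\ i<j<i+N. \]
Then $v_{i-1}+v_{i+1}=c_iv_i$ for an $N$-periodic real sequence $(c_i)$. The \emph{action} of $P$ is
\[ S(P):=\sum_{i=1}^N(c_i-2). \]

(b) The Ising model on $P$ has spins $\sigma_i$, $i\in\Z/N\Z$, and partition function
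\[ Z(P):=\sum_\sigma\exp\Big(\beta\sum_{1\le i<j\le N}|[v_i,v_j]|^{-s}\sigma_i\sigma_j\Big). \]
We denote its expectation by $\E_P$ and put $\phi_P(h):=\sum_{i=1}^Nh(v_i)\sigma_i$ for $h\in\cC$. The \emph{excess free energy} of $P$ is
\[ G(P):=\log Z(P)-N(P)\,p(\beta). \]
\end{defn}

Both $S$ and $G$ are invariant under $\SL_2(\R)$. These polygons are classical, and $\sum c_i$ is a discrete form of the integral of the Schwarzian derivative (see \cite{Ta11}). The Dyson model itself corresponds to the infinite sequence $v_k=(1,k)$, for which all $c_k$ equal $2$.

\begin{defn}
An \emph{arc} is a sequence $A=(v_0,\dots,v_n)$, $n\ge2$, with $[v_i,v_{i+1}]=1$ and $[v_i,v_j]>0$ for $i<j$. Let $\theta$ be the linear reflection with $\theta v_0=-v_0$ and $\theta v_n=v_n$. The \emph{double} of $A$ is the polygon $P_A$ with the $2n$ vertices
\[ v_0,\dots,v_n,\theta v_{n-1},\dots,\theta v_1. \]
We say that $av_0+bv_n$ lies \emph{inside} $A$ if $ab>0$ and \emph{outside} $A$ if $ab<0$. A \emph{cut} of a polygon is, after a shift of the indices, a pair of arcs $A=(v_0,\dots,v_n)$ and $B=(v_n,\dots,v_N)$.
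\end{defn}

The interior vertices of $A$ lie inside $A$. Their images under $\theta$ and the interior vertices of $B$ lie outside. The reflection belonging to $B$ is $-\theta$.

\begin{ex}\label{ex:L}
Let $L_n$ be the double of the straight arc $A_n:=((1,k))_{|k|\le n}$. Here $\theta(a,b)=(b/n,na)$ induces the inversion $x\mapsto n^2/x$, and the new vertices are $(k/n,n)$, $|k|<n$. All $c_i$ equal $2$, except at the two ends of $A_n$, where they equal $2-\frac1n$. Thus
\[ N(L_n)=4n\quad\text{and}\quad S(L_n)=-2/n. \]
\end{ex}

\begin{lem}\label{lem:add}
For every cut $(A,B)$ of $P$,
\[ N(P_A)+N(P_B)=2N(P)\quad\text{and}\quad S(P_A)+S(P_B)=2S(P). \]
\end{lem}

\begin{proof}
The first identity is clear. The coefficient $c_i$ of an interior vertex of either arc occurs twice in the double of that arc. Write $v_i=a_iv_0+b_iv_n$. The coefficient at $v_n$ is $b_{n-1}+b_{n+1}$ in $P$, it is $2b_{n-1}$ in $P_A$, and it is $2b_{n+1}$ in $P_B$. The same computation applies at $v_0$.
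\end{proof}

\subsection{The Hilbert space of a cut}

Let $\fh:=L^2((0,\infty),\Gamma(s)^{-1}\lambda^{s-1}d\lambda)$ and $e_x(\lambda):=e^{-x\lambda}$, so that
\begin{equation}\label{eq:lap}
\la e_x,e_y\ra=(x+y)^{-s}\quad\text{for}\quad x,y>0.
\end{equation}
Scalar products are linear in the second argument. The symmetric Fock space $\cF$ over $\fh$ is generated by the linearly independent exponential vectors $\Exp(\xi)$, $\xi\in\fh$, which satisfy $\la\Exp(\xi),\Exp(\xi')\ra=e^{\la\xi,\xi'\ra}$.

\begin{prop}\label{prop:rp}
Let $(A,B)$ be a cut of the polygon $P$.
\begin{itemize}
\item[\rm(a)] There is an angle $\vartheta\in[0,\frac\pi2)$ with
\[ \cos\vartheta=\exp\big(G(P)-\tfrac12G(P_A)-\tfrac12G(P_B)\big). \]
In particular, $2G(P)\le G(P_A)+G(P_B)$.
\item[\rm(b)] Suppose that $h\in\cC$ is given outside $A$ by a finite sum $h(v)=\sum_jt_j|[w_j,v]|^{-s}$, where $t_j\in\R$ and all $w_j$ lie inside $A$. Then
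\[ \big|\E_P(e^{i\phi_P(h)})-\E_{P_A}(e^{i\phi_{P_A}(h)})\big|
\le\exp\Big(\frac1{2\beta}\sum_{j,l}t_jt_l|[w_j,\theta w_l]|^{-s}\Big)\tan\vartheta. \]
\end{itemize}
\end{prop}

\begin{proof}
(a) For $v=av_0+bv_n$ with $ab\neq0$, put
\[ \eta(v):=\beta^{1/2}[v_0,v_n]^{-s/2}|b|^{-s}e_{|a/b|}\in\fh. \]
Then $\eta(\pm\theta v)=\eta(v)$. If $v$ lies inside and $v'=a'v_0+b'v_n$ lies outside $A$, then $|[v,v']|=[v_0,v_n](|ab'|+|a'b|)$, so that \eqref{eq:lap} gives
\begin{equation}\label{eq:eta}
\la\eta(v),\eta(v')\ra=\beta|[v,v']|^{-s}.
\end{equation}
Let $I_A(\sigma)$ be the sum of $\beta|[v_i,v_j]|^{-s}\sigma_i\sigma_j$ over $0\le i<j\le n$, where the pair $(0,n)$ is given the weight $\frac12$. We define a vector $\Psi_A\in\cF^4$, with components indexed by $(\sigma_0,\sigma_n)$, by
\[ \Psi_A(\sigma_0,\sigma_n):=\sum_{\sigma_1,\dots,\sigma_{n-1}}e^{I_A(\sigma)}\Exp(\xi_\sigma),
\qquad \xi_\sigma:=\sum_{k=1}^{n-1}\sigma_k\eta(v_k). \]
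We define $\Psi_B(\sigma_0,\sigma_n)$ in the same way, with $\sigma_N=\sigma_0$ and the same map $\eta$. By \eqref{eq:eta},
\[ \la\Psi_B,\Psi_A\ra=Z(P),\qquad\|\Psi_A\|^2=Z(P_A),\qquad\|\Psi_B\|^2=Z(P_B). \]
In view of Lemma~\ref{lem:add}, (a) holds for the angle $\vartheta$ between $\Psi_A$ and $\Psi_B$.

(b) For $\rho:=\beta^{-1}\sum_jt_j\eta(w_j)$ we have $h(v)=\la\eta(v),\rho\ra$ outside $A$. Put
\[ \Psi_A^h(\sigma_0,\sigma_n):=\sum_{\sigma_1,\dots,\sigma_{n-1}}
e^{I_A(\sigma)+i\sum_{k=0}^nh(v_k)\sigma_k}\Exp(\xi_\sigma+i\rho). \]
Then
\[ \E_P(e^{i\phi_P(h)})-\E_{P_A}(e^{i\phi_{P_A}(h)})
=\Big\la\frac{\Psi_B}{\la\Psi_B,\Psi_A\ra}-\frac{\Psi_A}{\|\Psi_A\|^2},\ \Psi_A^h\Big\ra. \]
The first vector on the right has norm $\|\Psi_A\|^{-1}\tan\vartheta$. As $\rho$ and the $\xi_\sigma$ are real, the real part of $\la\xi_\sigma+i\rho,\xi_{\sigma'}+i\rho\ra$ is $\la\xi_\sigma,\xi_{\sigma'}\ra+\|\rho\|^2$. Taking absolute values term by term, we get $\|\Psi_A^h\|^2\le e^{\|\rho\|^2}\|\Psi_A\|^2$. Finally, $\|\rho\|^2=\beta^{-1}\sum_{j,l}t_jt_l|[w_j,\theta w_l]|^{-s}$ by \eqref{eq:eta}.
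\end{proof}

\section{The excess free energy}\label{sec:4}

We now show that the angle in Proposition~\ref{prop:rp} is small when a long straight arc is cut from $L_m$. This requires an upper bound on $G$ for all polygons of bounded action, and a lower bound for one sequence of polygons.

\subsection{An upper bound}

The following lemma is a chessboard estimate in the spirit of \cite{FILS78}. The homogeneity of the couplings allows cells of different lengths.

\begin{lem}\label{lem:pack}
Let $x_1<\dots<x_N$ and $b_i,\gamma_i>0$, with $x_{i+1}-x_i\ge\frac12(b_i+b_{i+1})$. Then the partition function $Z$ of the Ising model with couplings
\[ J_{ij}=(\gamma_i\gamma_j)^{1/2}(b_ib_j)^{s/2}|x_i-x_j|^{-s} \]
satisfies $\log Z\le\sum_ip(\gamma_i)$.
\end{lem}

\begin{proof}
Let $\mathcal D\subseteq\cF$ be the span of the vectors $\Exp(\xi)$, where $\xi$ is a finite real linear combination of the $e_x$, $x>0$. For $\gamma,b>0$, put $\eta:=\gamma^{1/2}b^{s/2}e_{b/2}$ and define $T=T_{\gamma,b}\colon\mathcal D\to\mathcal D$ by
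\[ T\Exp(\xi):=\sum_{\sigma=\pm1}e^{\sigma\la\eta,\xi\ra}\Exp(e_b\xi+\sigma\eta). \]
This operator is symmetric. By iteration, $\la\Exp(\xi),T^n\Exp(\xi)\ra$ is $e^{\la\xi,e_{nb}\xi\ra}$ times the partition function of $n$ spins with couplings $\la\eta,e_{(|i-j|-1)b}\eta\ra=\gamma|i-j|^{-s}$ and external fields
\[ \la\eta,e_{(j-1)b}\xi\ra+\la\eta,e_{(n-j)b}\xi\ra,\qquad j=1,\dots,n. \]
Since $s>1$, the sum of the absolute values of these fields is bounded in $n$. Hence $\limsup_n\|T^n\Psi\|^{1/n}\le e^{p(\gamma)}$ for all $\Psi\in\mathcal D$. Repeated use of the Cauchy--Schwarz inequality gives
$\|T\Psi\|\le\|\Psi\|^{1-2^{-k}}\|T^{2^k}\Psi\|^{2^{-k}}$, and therefore
\[ \|T_{\gamma,b}\|\le e^{p(\gamma)}. \]

For $t\ge0$, the operator $V_t\Exp(\xi):=\Exp(e_t\xi)$ is the second quantization of a contraction, hence a contraction. With $t_i:=x_{i+1}-x_i-\frac12(b_i+b_{i+1})$, the same iteration yields
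\[ Z=\la\Exp(0),T_{\gamma_N,b_N}V_{t_{N-1}}\cdots T_{\gamma_2,b_2}V_{t_1}T_{\gamma_1,b_1}\Exp(0)\ra. \]
The assertion follows.
\end{proof}

\begin{lem}\label{lem:coord}
After applying an element of $\SL_2(\R)$, every polygon $P$ has the form $v_i=y_i(1,x_i)$, $1\le i\le N$, where $y_i>0$ and $x_{i+1}-x_i=(y_iy_{i+1})^{-1}$, and where the numbers
\[ k_i:=\frac12\Big(\frac{y_{i+1}}{y_i}+\frac{y_i}{y_{i+1}}\Big)\ge1
\quad\text{satisfy}\quad 2\sum_{i=1}^{N-1}(k_i-1)=S(P)+4. \]
\end{lem}

\begin{proof}
Put $y_i:=[v_0+v_1,v_i]$. Then $y_i>0$ for $1\le i\le N$, with $y_1=y_N=1$ and $y_0=y_{N+1}=-1$. Choosing $[v_0+v_1,\cdot\,]$ as the first coordinate gives the asserted form. Since $c_i=(y_{i-1}+y_{i+1})/y_i$, we have $\sum_{i=1}^Nc_i=2\sum_{i=1}^{N-1}k_i-2$.
\end{proof}

\begin{prop}\label{prop:upper}
If $S(P)\le1$, then $G(P)\le25\beta\zeta(s)$.
\end{prop}

\begin{proof}
In the notation of Lemma~\ref{lem:coord}, put $k_0=k_N:=1$ and
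\[ m_i:=\max(k_{i-1},k_i),\qquad b_i:=m_i^{-1}y_i^{-2},\qquad\gamma_i:=\beta m_i^s. \]
Then
\[ \frac{b_i+b_{i+1}}2\le\frac{y_i^{-2}+y_{i+1}^{-2}}{2k_i}=\frac1{y_iy_{i+1}}=x_{i+1}-x_i, \]
and the couplings in Lemma~\ref{lem:pack} are $\beta(y_iy_j|x_i-x_j|)^{-s}=\beta|[v_i,v_j]|^{-s}$. Consequently
\[ G(P)\le\sum_i\big(p(\gamma_i)-p(\beta)\big)\le\beta\zeta(s)\sum_i(m_i^2-1). \]
Lemma~\ref{lem:coord} gives $m_i\le4$ and $\sum_i(m_i-1)\le5$, so the last sum is at most $25$.
\end{proof}

\subsection{A lower bound}

The upper bound holds at every temperature. The next proposition uses the critical decay \eqref{eq:two}.

\begin{prop}\label{prop:lower}
For odd $N$, let $R_N$ be the regular polygon with vertices
$v_j=(\sin\frac\pi N)^{-1/2}(\cos\frac{\pi j}N,\sin\frac{\pi j}N)$. Then $S(R_N)<0$ and $G(R_N)\ge-C$.
\end{prop}

\begin{proof}
All $c_i$ equal $2\cos\frac\pi N$, so $S(R_N)<0$. Write $N=2r+1$. For $M\ge N$, let $Z^r_M$ be the partition function on $\Z/M\Z$ with the coupling $\beta k^{-s}$ at cyclic distance $k\le r$ and no other couplings. Let $p_r:=\lim_MM^{-1}\log Z_M^r$ be the pressure of this finite range interaction. Since $[v_j,v_{j+k}]=\sin\frac{\pi k}N/\sin\frac\pi N\le k$, (A1) implies $Z(R_N)\ge Z_N^r$.

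Next we claim that $Z^r_{2M}\le(Z^r_M)^2$. This is a case of Ruozzi's inequality for covering graphs \cite{Ru12}, and it can be seen with the variables of Ginibre \cite{Gi70}. Let $\sigma_i,\sigma_i'$ be the two spins lying over $i\in\Z/M\Z$, and put $a_i:=(\sigma_i+\sigma_i')/\sqrt2$ and $b_i:=(\sigma_i-\sigma_i')/\sqrt2$. The two edges over $\{i,j\}$ contribute $J_{ij}(a_ia_j\pm b_ib_j)$ to the exponent. For two disjoint copies of $\Z/M\Z$ all signs are positive. As $\sum_{\sigma_i,\sigma_i'}a_i^kb_i^l\ge0$ for all $k,l\ge0$, the claim follows by expanding the exponential. Iterating it, we get $\log Z_N^r\ge Np_r$.

Finally, Jensen's inequality on long intervals, together with (A1) and \eqref{eq:two}, shows that
\[ p(\beta)-p_r\le\beta\sum_{k>r}k^{-s}\E(\sigma_0\sigma_k)\le C\sum_{k>r}k^{-2}\le\frac Cr. \]
Thus $G(R_N)\ge-CN/r\ge-3C$.
\end{proof}

\subsection{The maximum principle}

For $0<\eps\le1$ we put
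\[ G_\eps:=\sup\{G(P)\colon N(P)\ge\eps^{-1},\ S(P)\le\eps\}. \]
These numbers decrease as $\eps\downarrow0$. By Propositions~\ref{prop:upper} and~\ref{prop:lower}, their limit $G_*$ is finite.

\begin{prop}\label{prop:max}
We have $G(L_n)\to G_*$. For $m>n$, let $\vartheta_{n,m}$ be the angle of the cut of $L_m$ into $A_n$ and the complementary arc. Then
\[ \lim_{n\to\infty}\ \sup_{m>n}\vartheta_{n,m}=0. \]
\end{prop}

\begin{proof}
Fix $n\ge3$. Choose polygons $P^\nu$ with $N(P^\nu)\ge\nu$, $S(P^\nu)\le1/\nu$ and $G(P^\nu)\to G_*$. By Lemma~\ref{lem:coord}, $\sum_i(k_i-1)$ is bounded in $\nu$. Hence $P^\nu$ contains an arc $A^\nu$ with $2n$ edges along which all $k_i$ tend to $1$. Along this arc $y_{i+1}/y_i\to1$, so that $c_i\to2$ at its interior vertices. We use $\SL_2(\R)$ to move the first two vertices of $A^\nu$ to those of $A_n$. The recursion $v_{i+1}=c_iv_i-v_{i-1}$ then shows that $A^\nu\to A_n$. Therefore
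\[ G(P_{A^\nu})\to G(L_n)\quad\text{and}\quad S(P_{A^\nu})\to-2/n. \]
Let $B^\nu$ be the complementary arc. By Lemma~\ref{lem:add}, $N(P_{B^\nu})\to\infty$, and $S(P_{B^\nu})\le3/n$ for large $\nu$. Proposition~\ref{prop:rp}(a) and Example~\ref{ex:L} now give
\[ 2G_*-G_{3/n}\le G(L_n)\le G_{3/n}. \]
This proves the first assertion.

The doubles arising from the cut of $L_m$ are $L_n$ and a polygon with $8m-4n$ vertices and action $\frac2n-\frac4m$. Both have excess free energy at most $G_{3/n}$. Hence $\cos\vartheta_{n,m}\ge\exp(G(L_m)-G_{3/n})$, which tends to $1$ uniformly in $m>n$.
\end{proof}

\section{Projective invariance}\label{sec:5}

In this section we compare the Dyson model with the model on $P_n:=D_nL_n$. Up to signs, the vertices of $P_n$ are permuted by the map $\theta(a,b)=(b,a)$, which induces the inversion $x\mapsto1/x$. The model on $P_n$ is thus exactly invariant under this inversion.

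\subsection{Projective invariance of the field}

\begin{prop}\label{prop:compare}
For every $h\in\cC$,
\begin{equation}\label{eq:compare}
\lim_{n\to\infty}\Big(\E(e^{i\phi_n(h)})-\E_{P_n}(e^{i\phi_{P_n}(h)})\Big)=0.
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1:} We fix $n$, put $Q_m:=D_nL_m$, and show that
\begin{equation}\label{eq:local}
\lim_{m\to\infty}\E_{Q_m}(e^{i\phi_{Q_m}(h)})=\E(e^{i\phi_n(h)}).
\end{equation}
The couplings between the vertices $(1,k)$ of $L_m$ are those of the Dyson model. There are fewer than $2m$ other vertices $(l/m,m)$, and $[(1,k),(l/m,m)]\ge m-|k|$. For fixed $k$, their total coupling to $\sigma_k$ is therefore $O(m^{1-s})$. Hence the conditional law of finitely many spins $\sigma_k$, given all the others, converges uniformly to that of the Dyson model. Every local limit is thus a Gibbs measure, and this measure is unique by (A4). The other vertices contribute $O(m^{1-s})$ to $\phi_{Q_m}(h)$, and the series $\phi_n(h)$ converges uniformly in $\sigma$. This proves \eqref{eq:local}.

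{\bf Step 2:} Let $\cC_0$ consist of those $h\in\cC$ which coincide for $|x|\ge1$ with a finite sum $\sum_jt_j|x-a_j|^{-s}$, where $|a_j|<1$. We apply Proposition~\ref{prop:rp}(b) to the arc $D_nA_n$ of $Q_m$, whose double is $P_n$, and to $w_j=(1,a_j)$. With \eqref{eq:local} we obtain
\[ \big|\E(e^{i\phi_n(h)})-\E_{P_n}(e^{i\phi_{P_n}(h)})\big|
\le\exp\Big(\frac1{2\beta}\sum_{j,l}\frac{t_jt_l}{(1-a_ja_l)^s}\Big)\sup_{m>n}\tan\vartheta_{n,m}. \]
By Proposition~\ref{prop:max}, \eqref{eq:compare} holds on $\cC_0$.

{\bf Step 3:} The subspace $\cC_0$ is dense in $\cC$. Indeed, in the coordinate $y=1/x\in[-1,1]$ we have $|x|^s|x-a|^{-s}=(1-ay)^{-s}$. Differentiating at $a=0$, we see that the closed span of these functions in $C([-1,1])$ contains all polynomials. So the restrictions of $\cC_0$ to $\{|x|\ge1\}$ are dense among those of $\cC$. The error of such an approximation extends to an element of $\cC$ of the same norm, and density follows.

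{\bf Step 4:} The function $h_0(x):=\min(1,|x|^{-s})$ belongs to $\cC_0$. Put $Y_n:=\phi_{P_n}(h_0)$. Step 2, applied to the multiples of $h_0$, and Lemma~\ref{lem:var} give
\[ \limsup_n\,\mathbb P(|Y_n|>2/u)\le\limsup_n\frac1u\int_{-u}^u\big(1-\E_{P_n}(e^{itY_n})\big)\,dt\le Cu^2 \]
for $u>0$. On the other hand, $\E_{P_n}(Y_n^4)\le3\,\E_{P_n}(Y_n^2)^2$ by (A2). By the Paley--Zygmund inequality, $Y_n^2\ge\frac12\E_{P_n}(Y_n^2)$ has probability at least $\frac1{12}$. Choosing $Cu^2<\frac1{12}$, we conclude that $\E_{P_n}(Y_n^2)$ is bounded. Since $|h|\le\|h\|h_0$, (A1) now yields
\[ \E_{P_n}(\phi_{P_n}(h)^2)\le C\|h\|^2\quad\text{for}\quad h\in\cC. \]
Together with Lemma~\ref{lem:var}, this shows that both terms in \eqref{eq:compare} are Lipschitz in $h$, uniformly in $n$. Steps 2 and 3 complete the proof.
\end{proof}

\begin{thm}\label{thm:inv} {\rm(Conformal invariance of the critical Dyson model)}
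Let $\frac12<H<1$. For all $g\in\PGL_2(\R)$ and $h\in\cC$,
\[ \lim_{n\to\infty}\Big(\E(e^{i\phi_n(U_gh)})-\E(e^{i\phi_n(h)})\Big)=0. \]
In particular, for every scaling limit $\phi$, the processes $(\phi(U_gh))_{h\in\cC}$ and $(\phi(h))_{h\in\cC}$ have the same law.
\end{thm}

\begin{proof}
The elements $g$ for which the limit vanishes for all $h$ form a group. It contains $x\mapsto1/x$ by Proposition~\ref{prop:compare}, because $\phi_{P_n}(h\circ\theta)$ and $\phi_{P_n}(h)$ have the same law. It contains $x\mapsto-x$, which is a symmetry of the lattice. The law of $\phi_n$ is invariant under translation by $\lfloor na\rfloor/n$, so Lemma~\ref{lem:var} and the strong continuity of $U$ show that it contains $x\mapsto x+a$ for all $a\in\R$. These maps generate $\PGL_2(\R)$. The last assertion follows by linearity in $h$.
\end{proof}

\subsection{Projective covariance of the correlation functions}

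For distinct $x_1,\dots,x_k\in\R$ we put
\[ W^n_k(x_1,\dots,x_k):=n^{k\Delta}\,\E(\sigma_{\lfloor nx_1\rfloor}\cdots\sigma_{\lfloor nx_k\rfloor}). \]

\begin{thm}\label{thm:limit}
Let $\phi$ be a scaling limit. Then the following hold.
\begin{itemize}
\item[\rm(a)] Along the corresponding subsequence, $W_k^n$ converges, locally uniformly off the diagonals, to a continuous function $W_k$. For $g\in\PGL_2(\R)$ with $g.x_j\ne\infty$,
\[ W_k(x_1,\dots,x_k)=\prod_j|g'(x_j)|^{\Delta}\cdot W_k(g.x_1,\dots,g.x_k). \]
\item[\rm(b)] There is an $a>0$ with $\E(\phi(h)\phi(h'))=a\la h,h'\ra_{\cH_H}$. Along the same subsequence, the normalized partial sums of the spins converge in finite dimensional distributions to an $H$-self-similar process $(X_t)_{t\in\R}$ with stationary increments and
\[ \E(X_tX_u)=\tfrac a2\big(|t|^{2H}+|u|^{2H}-|t-u|^{2H}\big). \]
\item[\rm(c)] The field $\phi$ is reflection positive. That is, if $\tau\in\PGL_2(\R)$ is an orientation reversing involution and $I$ is one of the two open intervals bounded by its fixed points, then the kernel $\E(e^{i\phi(h')-i\phi(U_\tau h)})$ is positive definite on the functions in $\cC$ supported in $I$.
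\end{itemize}
\end{thm}

\begin{proof}
(a) For odd $k$ the correlations vanish. For even $k$, (A2) and \eqref{eq:two} give the locally integrable bound
\begin{equation}\label{eq:dom}
0\le W_k^n(x_1,\dots,x_k)\le C^k\sum_{\text{pairings}}\ \prod_{\{i,j\}}|x_i-x_j|^{-2\Delta}.
\end{equation}
Consider $k$ lattice sites whose consecutive gaps are at least $\delta n$. As a function of one gap $t$, their correlation has the form $\la\xi,T^t\xi'\ra$, where $0\le T\le1$ is the transfer operator of (A5). Put $t':=\lfloor t/3\rfloor$. Increasing $t$ by one changes the correlation by at most
\[ \|T^{t'}\xi\|\,\|T^{t'}\xi'\|\,\|T^{t-2t'}(1-T)\|\le C_{k,\delta}\,n^{-k\Delta-1}. \]
Here we use that $\|T^{t'}\xi\|^2$ and $\|T^{t'}\xi'\|^2$ are correlations of altogether $2k$ sites with gaps at least of order $\delta n$, to which \eqref{eq:dom} applies.

By the Arzel\`a--Ascoli theorem, applied to interpolations of the $W_k^n$, every subsequence has a further subsequence converging locally uniformly to a continuous function $W_k$. Lemma~\ref{lem:var} and dominated convergence show that
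\[ \E(\phi(h_1)\cdots\phi(h_k))=\int_{\R^k}W_k(x)\prod_jh_j(x_j)\,dx\quad\text{for}\quad h_j\in C_c(\R). \]
This determines $W_k$ and proves convergence. The transformation rule follows from Theorem~\ref{thm:inv} by a change of variables.

(b) By (a), $W_2(x,y)$ is a multiple of $|x-y|^{2H-2}$. This gives the covariance on $C_c(\R)$ with some $a\ge0$. The first bound in Lemma~\ref{lem:var} allows us to approximate elements of $\cC$, and indicator functions of bounded intervals, by elements of $C_c(\R)$, with an error in $L^2$ that is small uniformly for large $n$. So $\phi$ extends to real elements of $\cH_H$, and we put $X_t:=\phi(b_t)$ with $b_t:=\chi_{[0,\infty)}-\chi_{[t,\infty)}$, as in \cite{JNO18}. This process is the limit of $\phi_n(b_t)$. Its invariance properties follow from Theorem~\ref{thm:inv}, and its covariance by integration. The lower bound in \eqref{eq:two} gives $\E(\phi_n(b_1)^2)\ge c$, so that $a>0$.

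(c) For $\tau(x)=-x$ and $I=(0,\infty)$, this is inherited from the lattice by (A5). All pairs $(\tau,I)$ are conjugate under $\PGL_2(\R)$, so Theorem~\ref{thm:inv} gives the general case.
\end{proof}

\begin{cor}\label{cor:ratio}
Formula \eqref{eq:main} holds, the limit being taken over all positive integers $n$.
\end{cor}

\begin{proof}
Let $k$ be even. For any scaling limit, (A1) and Theorem~\ref{thm:limit}(b) give $W_k(x)\ge\prod_jW_2(x_{2j-1},x_{2j})>0$. By Theorem~\ref{thm:limit}(a), \eqref{eq:main} holds along the corresponding subsequence. Its right hand side is the same for all scaling limits, so the assertion follows from Lemma~\ref{lem:var}.
\end{proof}

\section{Non-Gaussian scaling limits}\label{sec:6}

We now show that, for $H>\frac34$, the process $X$ is not a multiple of fractional Brownian motion. As in Hutchcroft's work on percolation \cite{Hu25}, the point is that mean field behavior is inconsistent with the size of the two-point function. Here the tools are the Lee--Yang theorem and the Lebowitz inequality.

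We write $\kappa_m$ for the $m$-th cumulant and put
\[ q_n:=-\kappa_4\Big(n^{-H}\sum_{k=1}^n\sigma_k\Big). \]
Then $q_1=2$, and $n^{2s}q_n$ increases with $n$ by (A2).

Fix an integer $M\ge2$. For $r\ge1$, let $Y=(Y_1,\dots,Y_M)$ be the vector of block spins
\[ Y_j:=r^{-H}\sum_{(j-1)r<k\le jr}\sigma_k. \]
Let $\Gamma$ be its covariance matrix and $B:=I+\beta\Gamma$. By \eqref{eq:two},
\begin{equation}\label{eq:B}
0\le B_{jl}\le C(1+|j-l|)^{s-2}\quad\text{and}\quad\sum_lB_{jl}\ge cM^{s-1},
\end{equation}
with constants independent of $M$ and $r$. By (A2), the quartic form $Q(t):=-\kappa_4(t\cdot Y)$ has non-negative coefficients. Their sum is
\[ \eps:=Q(\1)=M^{2s}q_{Mr},\qquad\text{where}\quad\1:=(1,\dots,1). \]
Let $\tilde Q$ be the corresponding form for the probability measure with density proportional to $e^{-\beta|Y|^2/2}$. This density subtracts $\beta r^{-s}$ from the coupling of any two spins in the same block. The resulting model is still ferromagnetic, so that $\tilde Q$ also has non-negative coefficients.

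\begin{lem}\label{lem:amp}
There are $\eps_M,C_M>0$, independent of $r$, such that $\eps\le\eps_M$ implies
\[ |Q(t)-\tilde Q(Bt)|\le C_M\,\eps^{3/2}|t|^4\quad\text{for}\quad t\in\R^M. \]
\end{lem}

\begin{proof}
In this proof, constants may depend on $M$, and the dot product on $\C^M$ is bilinear. For $t\in[0,1]^M$, (A3) gives $\E(e^{u\,t\cdot Y})=\prod_l(1+u^2/\tau_l^2)$ with $\tau_l>0$. Expanding the logarithm, we find $\sum_l\tau_l^{-4}=Q(t)/12\le\eps$. Hence, for $m\ge2$, the homogeneous polynomial $f_m(t):=\kappa_{2m}(t\cdot Y)/(2m)!$ satisfies
\[ |f_m(t)|\le\sum_l\tau_l^{-2m}\le\eps^{m/2}\quad\text{on}\quad[0,1]^M. \]
Put $d:=2m$ and let $\mathbf e_1,\dots,\mathbf e_M$ be the standard basis. The symmetric multilinear form of $f_m$ has the coefficients
\[ \frac1{d!}\sum_{J\subseteq\{1,\dots,d\}}(-1)^{d-|J|}f_m\Big(\sum_{i\in J}\mathbf e_{j_i}\Big), \]
which are bounded by $(2e)^d\eps^{m/2}$. Thus $|f_m(z)|\le(C|z|)^{2m}\eps^{m/2}$ on $\C^M$. For small $\eps$ we can sum the cumulant series and obtain
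\begin{equation}\label{eq:edge}
\E(e^{z\cdot Y})=e^{z\cdot\Gamma z/2}\Big(1-\frac{Q(z)}{24}+O\big(\eps^{3/2}(1+|z|)^8\big)\Big)
\quad\text{for}\quad|z|\le2\eps^{-1/8}.
\end{equation}

Let $V$ be an independent centered Gaussian vector with covariance $\beta I$. For $z\in\C^M$ with $|z|\le1$, put
\[ F(z):=\E(e^{z\cdot Y-\beta|Y|^2/2})=\E(e^{(z+iV)\cdot Y}). \]
We condition on $V$ and insert \eqref{eq:edge} at the point $z+iV$. The conditional expectation and the exponential factor in \eqref{eq:edge} are both bounded uniformly in $V$. The event $|V|>\eps^{-1/8}$ therefore contributes $O(\eps^2)$, both to $F(z)$ and to the expectation of the main term. Completing the square in the Gaussian integral gives
\[ F(z)=(\det B)^{-1/2}e^{z\cdot\Gamma B^{-1}z/2}
\Big(1-\frac1{24}\E\big(Q(B^{-1}z+iV')\big)+O(\eps^{3/2})\Big), \]
where $V'$ is centered Gaussian with covariance $\beta B^{-1}$. The last expectation is a polynomial in $z$ with coefficients $O(\eps)$, and its part of degree four is $Q(B^{-1}z)$. The part of degree four of $\log F$ is $-\tilde Q/24$. Taking logarithms and using Cauchy's estimates, we get $\tilde Q(z)=Q(B^{-1}z)+O(\eps^{3/2}|z|^4)$. Now put $z=Bt$.
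\end{proof}

\begin{thm}\label{thm:nongauss}
If $\frac34<H<1$, then $\inf_nq_n>0$. In particular, no scaling limit is Gaussian.
\end{thm}

\begin{proof}
Put $\Sigma_M:=\sum_{l=1}^Ml^{4s-8}$. By H\"older's inequality and \eqref{eq:B},
\[ \sum_lB_{j_1l}B_{j_2l}B_{j_3l}B_{j_4l}\le C\,\Sigma_M \]
for all $j_1,\dots,j_4$. As $\tilde Q$ has non-negative coefficients, it follows that
\[ \sum_l\tilde Q(B\mathbf e_l)\le C\,\Sigma_M\,\tilde Q(\1)\le C'\,\Sigma_M\,M^{4-4s}\,\tilde Q(B\1). \]
We have $Q(\mathbf e_l)=q_r$ and $Q(\1)=M^{2s}q_{Mr}$. If $M^{2s}q_{Mr}\le\eps_M$, then Lemma~\ref{lem:amp} turns the last inequality into
\[ q_r\le\big(C'M^{3-2s}\,\Sigma_M+C_M'\,q_{Mr}^{1/2}\big)\,q_{Mr}. \]
For $\frac32<s<2$, the quantity
\[ M^{3-2s}\,\Sigma_M\le C\big(M^{3-2s}\log M+M^{2s-4}\big) \]
tends to $0$ as $M\to\infty$. We can therefore fix first $M$ and then $\delta\in(0,2)$ such that, for all $r$,
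\[ q_{Mr}<\delta\quad\Longrightarrow\quad q_r\le q_{Mr}. \]
If $q_{M^j}<\delta$ for some $j$, then iteration gives $q_1<\delta$, contradicting $q_1=2$. Hence $q_{M^j}\ge\delta$ for all $j$, and the monotonicity of $n^{2s}q_n$ yields $q_n\ge\delta M^{-2s}$ for all $n$.

By Lemma~\ref{lem:var}, cumulants pass to the limit, so that $\kappa_4(X_1)<0$ for every scaling limit $\phi$. Since $X_1$ lies in the closed span of the variables $\phi(h)$, the field $\phi$ is not Gaussian.
\end{proof}

\begin{rem}
(a) The threshold is sharp, because the scaling limits are Gaussian for $H\le\frac34$ (\cite{Pa23}).

(b) By (A2), $X_1$ has sub-Gaussian tails. So $X$ is not one of the Hermite processes obtained by integrating a Wick power of order at least two of a Gaussian noise.
\end{rem}

\section{Perspectives}\label{sec:7}

We close with two questions which the argument leaves open.

\subsection{Uniqueness of the limit}

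Theorem~\ref{thm:inv} compares the model at any two scales of bounded ratio. It does not exclude a slow drift through a family of projectively invariant laws. For example, our results give $\E(\sigma_0\sigma_n)=\ell(n)n^{2H-2}$, where $\ell$ is slowly varying and lies between two positive constants, but they do not show that $\ell$ converges.

\begin{prob}
Is the scaling limit unique for $\frac34<H<1$?
\end{prob}

\subsection{Higher dimensions}

The kernels $\|x-y\|^{-\alpha}$ on $\R^d$ are positive under inversions in a suitable range of $\alpha$ (\cite{FL10,NO14}). Two features of the line were essential above. Spin configurations could be doubled along a mirror without changing their local structure, and the correction to the bulk free energy was bounded. For $d\ge2$ one expects an unbounded correction coming from curvature.

\begin{prob}
Is there an analog of Proposition~\ref{prop:max} for critical long-range models in dimension $d\ge2$, once the curvature terms are removed?
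\end{prob}

\appendix

\section{Ising ferromagnets}\label{app}

Statements (A1)--(A3) hold for finite Ising models with non-negative pair couplings and no external field, and hence for local limits of such models.

\begin{itemize}
\item[(A1)] (Griffiths inequalities; \cite{Gi70}) For $\sigma_A:=\prod_{i\in A}\sigma_i$ we have $\E(\sigma_A)\ge0$ and $\E(\sigma_A\sigma_B)\ge\E(\sigma_A)\E(\sigma_B)$. In particular, correlations and partition functions increase with the couplings.
\item[(A2)] (Gaussian inequality; \cite{Ne75a}) For sites $i_1,\dots,i_{2k}$, not necessarily distinct, $\E(\sigma_{i_1}\cdots\sigma_{i_{2k}})$ is at most the sum over all pairings of the products of the two-point functions. The case $k=2$ is the Lebowitz inequality \cite{Le74}: joint fourth cumulants of spins are non-positive.
\item[(A3)] (Lee--Yang theorem; see \cite{Ne75b}) If $Y$ is a finite linear combination of spins with non-negative coefficients, then all zeros of $\E(e^{uY})$ are imaginary. Being even and of exponential type, this function has the form $\prod_l(1+u^2/\tau_l^2)$ with $\tau_l>0$.
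\end{itemize}

The remaining statements concern the Dyson model with $1<s<2$.

\begin{itemize}
\item[(A4)] (\cite{ADS15}) The spontaneous magnetization vanishes at the critical point $\beta$. Hence the Gibbs measure at $\beta$ is unique, and it is the limit of the measures on finite intervals with free boundary conditions.
\item[(A5)] (\cite{FILS78}) This measure is reflection positive for $k\mapsto-k$ and for $k\mapsto1-k$. Consequently, on the Hilbert space defined by the first reflection and the functions of $(\sigma_k)_{k\ge0}$, the shift induces an operator $T$ with $0\le T\le1$. Moreover, for $\beta/2\le\gamma<\beta$, the Fourier transform of the two-point function at inverse temperature $\gamma$ is at most $C|\omega|^{1-s}$ on $[-\pi,\pi]$ (infrared bound).
\item[(A6)] (\cite{DT16}) For every finite set $\Lambda\subseteq\Z$ containing $0$,
\[ \sum_{i\in\Lambda}\sum_{j\notin\Lambda}|i-j|^{-s}\,\E(\sigma_0\sigma_i)\ge c. \]
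\end{itemize}

The following consequence is well known (cf.\ \cite{Pa23}).

\begin{lem}\label{lem:two}
The estimates \eqref{eq:two} hold.
\end{lem}

\begin{proof}
For $\beta/2\le\gamma<\beta$, the infrared bound shows that the variance of $\sigma_1+\dots+\sigma_n$ is at most
\[ C\int_{-\pi}^\pi|\omega|^{1-s}\min(n,|\omega|^{-1})^2\,d\omega\le C'n^s. \]
By (A1), correlations with free boundary conditions are left continuous in $\gamma$, so the bound persists at $\beta$. By (A5), $\E(\sigma_0\sigma_k)=\la\xi,T^k\xi\ra$ decreases for $k\ge0$. This gives the upper bound.

For the lower bound, apply (A6) to $\Lambda=[-m,m]$ and sum over $m=0,\dots,n$. Since $\sum_{j\notin\Lambda}|i-j|^{-s}\le C(m+1-|i|)^{1-s}$, we obtain
\[ c\,(n+1)\le C(n+1)^{2-s}\sum_{|i|\le n}\E(\sigma_0\sigma_i).\qedhere \]
\end{proof}

\begin{thebibliography}{PRRZ16}

\bibitem[Ab18]{Ab18} A.~Abdesselam, \emph{Towards three-dimensional conformal probability}, $p$-Adic Numbers Ultrametric Anal. Appl. {\bf 10} (2018), 233--252.

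\bibitem[AL91]{AL91} I.~Affleck and A.~W.~W.~Ludwig, \emph{Universal noninteger ``ground-state degeneracy'' in critical quantum systems}, Phys. Rev. Lett. {\bf 67} (1991), 161--164.

\bibitem[ADS15]{ADS15} M.~Aizenman, H.~Duminil-Copin and V.~Sidoravicius, \emph{Random currents and continuity of Ising model's spontaneous magnetization}, Comm. Math. Phys. {\bf 334} (2015), 719--742.

\bibitem[AF88]{AF88} M.~Aizenman and R.~Fern\'andez, \emph{Critical exponents for long-range interactions}, Lett. Math. Phys. {\bf 16} (1988), 39--49.

\bibitem[CHI15]{CHI15} D.~Chelkak, C.~Hongler and K.~Izyurov, \emph{Conformal invariance of spin correlations in the planar Ising model}, Ann. of Math. {\bf 181} (2015), 1087--1138.

\bibitem[CKR22]{CKR22} G.~Cuomo, Z.~Komargodski and A.~Raviv-Moshe, \emph{Renormalization group flows on line defects}, Phys. Rev. Lett. {\bf 128} (2022), 021603.

\bibitem[DT16]{DT16} H.~Duminil-Copin and V.~Tassion, \emph{A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model}, Comm. Math. Phys. {\bf 343} (2016), 725--745; correction, {\bf 359} (2018), 821--822.

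\bibitem[Dy69]{Dy69} F.~J.~Dyson, \emph{Existence of a phase-transition in a one-dimensional Ising ferromagnet}, Comm. Math. Phys. {\bf 12} (1969), 91--107.

\bibitem[FL10]{FL10} R.~L.~Frank and E.~H.~Lieb, \emph{Inversion positivity and the sharp Hardy--Littlewood--Sobolev inequality}, Calc. Var. Partial Differential Equations {\bf 39} (2010), 85--99.

\bibitem[FK04]{FK04} D.~Friedan and A.~Konechny, \emph{Boundary entropy of one-dimensional quantum systems at low temperature}, Phys. Rev. Lett. {\bf 93} (2004), 030402.

\bibitem[FILS78]{FILS78} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon, \emph{Phase transitions and reflection positivity. I. General theory and long range lattice models}, Comm. Math. Phys. {\bf 62} (1978), 1--34.

\bibitem[Gi70]{Gi70} J.~Ginibre, \emph{General formulation of Griffiths' inequalities}, Comm. Math. Phys. {\bf 16} (1970), 310--328.

\bibitem[Hu25]{Hu25} T.~Hutchcroft, \emph{Critical long-range percolation II: Low effective dimension}, preprint, 2025.

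\bibitem[JNO18]{JNO18} P.~Jorgensen, K.-H.~Neeb and G.~\'Olafsson, \emph{Reflection negative kernels and fractional Brownian motion}, Symmetry {\bf 10} (2018), 191.

\bibitem[Le74]{Le74} J.~L.~Lebowitz, \emph{GHS and other inequalities}, Comm. Math. Phys. {\bf 35} (1974), 87--92.

\bibitem[NO14]{NO14} K.-H.~Neeb and G.~\'Olafsson, \emph{Reflection positivity and conformal symmetry}, J. Funct. Anal. {\bf 266} (2014), 2174--2224.

\bibitem[Ne75a]{Ne75a} C.~M.~Newman, \emph{Gaussian correlation inequalities for ferromagnets}, Z. Wahrsch. Verw. Gebiete {\bf 33} (1975), 75--93.

\bibitem[Ne75b]{Ne75b} C.~M.~Newman, \emph{Inequalities for Ising models and field theories which obey the Lee--Yang theorem}, Comm. Math. Phys. {\bf 41} (1975), 1--9.

\bibitem[OS73]{OS73} K.~Osterwalder and R.~Schrader, \emph{Axioms for Euclidean Green's functions}, Comm. Math. Phys. {\bf 31} (1973), 83--112.

\bibitem[Pa23]{Pa23} R.~Panis, \emph{Triviality of the scaling limits of critical Ising and $\varphi^4$ models with effective dimension at least four}, arXiv:2309.05797.

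\bibitem[PRRZ16]{PRRZ16} M.~F.~Paulos, S.~Rychkov, B.~C.~van Rees and B.~Zan, \emph{Conformal invariance in the long-range Ising model}, Nuclear Phys. B {\bf 902} (2016), 246--291.

\bibitem[Po70]{Po70} A.~M.~Polyakov,  \emph{Conformal symmetry of critical fluctuations}, JETP Lett. {\bf 12} (1970), 381--383.

\bibitem[Ru12]{Ru12} N.~Ruozzi, \emph{The Bethe partition function of log-supermodular graphical models}, Advances in Neural Information Processing Systems {\bf 25} (2012).

\bibitem[Sl18]{Sl18} G.~Slade, \emph{Critical exponents for long-range $O(n)$ models below the upper critical dimension}, Comm. Math. Phys. {\bf 358} (2018), 343--436.

\bibitem[Ta11]{Ta11} S.~Tabachnikov, \emph{Variations on R.~Schwartz's inequality for the Schwarzian}, Discrete Comput. Geom. {\bf 46} (2011), 724--742.

\end{thebibliography}

\end{document}
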